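\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{claim}[equation]{Claim}
\numberwithin{equation}{section}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\pO}{\partial\Omega}
\newcommand{\qd}{\mathsf{d}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\td}{\tilde\delta}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[A converse to the Carleson measure theorems]{Every $A_\infty$ elliptic measure comes from a Dahlberg--Kenig--Pipher perturbation of the Laplacian}
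\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carleson measure conditions on the coefficients of a divergence form operator force its elliptic measure to be an $A_\infty$ weight, and vanishing Carleson conditions force the logarithm of its kernel into $VMO$. We prove the converse, at the level of measures, in all dimensions $n+1\ge3$. In a chord-arc domain, every elliptic measure in $A_\infty$ is exactly the elliptic measure of a symmetric operator that satisfies the Dahlberg--Kenig--Pipher condition and is a Carleson perturbation of the Laplacian. With harmonic measure in place of surface measure, the converse of the perturbation theorem holds in all uniform domains with the capacity density condition, together with vanishing and small constant versions. These results follow from one pointwise estimate for the coefficients that we construct.
\end{abstract}

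\maketitle
\tableofcontents

\section{Introduction}

This article is about a converse to the theorems that derive regularity of the elliptic measure $\omega_L$ of $L=-\dv A\nabla$ from a Carleson measure condition on $A$. There are two classical conditions of this kind, both going back to Dahlberg. The first bounds the distance from $A$ to the identity. Fefferman, Kenig and Pipher \cite{FKP}, following \cite{Dah}, proved that it implies $\omega_L\in A_\infty$. The second, the Dahlberg--Kenig--Pipher (DKP) condition, bounds the oscillation of $A$, and it has the same consequence by Kenig and Pipher \cite{KP}. Each theorem has an endpoint version, in which the Carleson measure has vanishing trace and the logarithm of the elliptic kernel lies in $VMO$. These are due to Escauriaza \cite{Esc} and to Bortz, Toro and Zhao \cite{BTZ}, respectively.

Neither condition is necessary for a given operator. A bi-Lipschitz change of variables that fixes the boundary and the pole preserves $\omega_L$, and it can destroy both. Lin, Yang, Yang, Yuan and Zhang \cite{LYYYZ} recently used such a map to refute the converse suggested by Kenig in \cite[Problem 3.2.23]{Ken}. The question that remains concerns the measures: \emph{does every $A_\infty$ elliptic measure come from some matrix that satisfies these conditions?} In the half-plane the answer is yes, by the version of the Beurling--Ahlfors extension in \cite[Section 4]{FKP}. That argument is two-dimensional. We show that the answer is yes in $\ree$ for every $n\ge2$.

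Our domains either have unbounded boundary, and then the pole is at infinity, or they are bounded. In the second case the pole is a fixed point $X_0$, and the prescribed measures are probability measures. Every elliptic measure $\mu$ in our domains is doubling and satisfies, for some $C$ and $\gamma>0$,
\begin{equation}\label{decay}
\mu(B(x,r))\le C\Big(\frac rR\Big)^{n-1+\gamma}\mu(B(x,R)),\qquad x\in\pO,\quad 0<r\le R<\diam\pO
\end{equation}
(see Lemma \ref{cfms}). Put $\delta(X)=\dist(X,\pO)$ and
\[
\kappa_A(X):=\sup_{B(X,\delta(X)/2)}\big(|A-\Id|+\delta|\nabla A|\big).
\]
A Carleson condition on $\kappa_A$ contains both of the conditions above.

\begin{theorem}\label{main1}
Let $\Omega\subset\ree$, $n\ge2$, be a chord-arc domain with surface measure $\sigma$. For a measure $\mu$ on $\pO$ the following are equivalent.
\begin{enumerate}
\item $\mu\in A_\infty(\sigma)$, and $\mu$ is the elliptic measure of some elliptic operator.
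\item $\mu\in A_\infty(\sigma)$, and $\mu$ satisfies \eqref{decay}.
\item $\mu$ is the elliptic measure of $-\dv A\nabla$ for a symmetric elliptic matrix $A\in C^1(\Omega)$ such that $\kappa_A^2\,\delta^{-1}dX$ is a Carleson measure.
\item $\mu$ is the elliptic measure of a DKP operator.
\end{enumerate}
\end{theorem}

The perturbation theorem is known to hold without any rectifiability, with the harmonic measure $\omega_0$ in place of $\sigma$ \cite{AHMT,FP}. Its converse holds in the same generality. The Carleson norms below are those of Definition \ref{carl.def}.

\begin{theorem}\label{main2}
Let $\Omega\subset\ree$, $n\ge2$, be a uniform domain with the capacity density condition, and let $\mu$ be a measure on $\pO$.
\begin{enumerate}
\item $\mu$ is the elliptic measure of a Carleson perturbation of the Laplacian if and only if $\mu=h\,\omega_0$ with $h\in A_\infty(\omega_0)$ and \eqref{decay} holds. In that case the matrix can be taken symmetric and $C^1$, with $\|\kappa_A\|_{\CC(\omega_0)}<\infty$.
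\item If in addition $\log h\in VMO(\omega_0)$, then $\kappa_A$ can be taken to have vanishing trace.
\item There is $t_0>0$ such that the conditions in (1) hold whenever $\mu=h\,\omega_0$ and $\|\log h\|_{BMO(\omega_0)}\le t_0$. One can then take $\|\kappa_A\|_{\CC(\omega_0)}\lesssim\|\log h\|^2_{BMO(\omega_0)}$.
\end{enumerate}
If $\Omega$ is chord-arc, the same Carleson estimates hold with respect to $\sigma$.
\end{theorem}

In particular we obtain the converses of the two endpoint theorems. The second statement below is a form of Kenig's converse that is true.

\begin{corollary}\label{main3}
Let $n\ge2$.
\begin{enumerate}
\item A weight $k$ on $\mathbb R^n$ is the elliptic kernel, with pole at infinity, of an operator in $\ree_+$ with the vanishing weak DKP condition if and only if $k\in A_\infty$, $\log k\in VMO$, and $k\,dx$ satisfies \eqref{decay}.
\item A probability density $k$ on the unit sphere of $\ree$ is the elliptic kernel, with pole at $0$, of a symmetric vanishing Carleson perturbation of the Laplacian if and only if $\log k\in VMO$.
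\end{enumerate}
\end{corollary}

The implications from coefficients to measures in these statements are known. The new content is the construction of $A$ with Carleson estimates. We know of no earlier result of this kind for $n\ge2$, even in the half-space.

Everything follows from Theorem \ref{quant}, which bounds $\kappa_A(X)$ pointwise by a number measuring how far $\mu$ is from a multiple of $\omega_0$ near $X$. To prove it we construct a function $U$ and a divergence free field $V$ with boundary flux $\mu$, and then solve $A\nabla U=V$ for $A$. Where $\mu$ is close to a multiple of $\omega_0$, this is a linear perturbation of the harmonic Green function. Elsewhere there are two obstacles. The function $U$ may be forced to have critical points, at which $V$ must vanish too. Also, the flux must travel in directions in which $U$ increases. We deal with the first obstacle through a nonlinear equation whose solution is harmonic wherever its gradient is small. We deal with the second by carrying the flux along thin wires, on which $U$ is made monotone. For $n\ge2$ such wires have small capacity and can be kept disjoint.

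To place the work in context, the small constant form of \cite{BTZ} was proved by Bortz, Egert and Saari \cite{BES} and by David, Li and Mayboroda \cite{DLM}. Escauriaza's theorem was extended to chord-arc domains in \cite{MPT}. Building the Green function before the operator is the method of David and Mayboroda \cite{DM}, who treated planar Cantor sets. The use of monotone paths, together with harmonicity near critical points, goes back to Calabi's work on harmonic one-forms \cite{Cal}. That thin conducting fibres create nonlocal interactions in dimension three is familiar in homogenization; see \cite{CS}. Our $\beta$-numbers are variants of Tolsa's $\alpha$-numbers \cite{Tol}, and their Carleson estimate is modelled on \cite{FKP,Buc}.

Section \ref{s2} contains the definitions and the estimate for weights. In Section \ref{s3} we recall the classical estimates and construct an approximate Green function. Section \ref{s4} proves the pointwise estimate, and Section \ref{s5} deduces the results above. Section \ref{s6} compares our results with the planar case. We work with unbounded boundaries until the Appendix, which treats bounded domains.

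\section{Preliminaries and Notation}\label{s2}

Throughout, $n\ge2$. A real matrix function $A$ is \emph{elliptic} if it is bounded and $A\xi\cdot\xi\ge c|\xi|^2$ for some $c>0$.

\begin{definition}[Domains]
A domain $\Omega$ is \emph{uniform} if any $X,Y\in\Omega$ are joined by a curve of length at most $C|X-Y|$, each point $Z$ of which is within arclength $C\delta(Z)$ of an endpoint. It has the \emph{capacity density condition} if
\[
\operatorname{cap}\big(\overline{B(x,r)}\setminus\Omega,B(x,2r)\big)\ge cr^{n-1},\qquad x\in\pO,\quad 0<r<\diam\pO .
\]
It is \emph{chord-arc} if it is uniform, has exterior corkscrews, and its boundary is $n$-Ahlfors regular.
\end{definition}

From now on $\Omega$ is uniform, has the capacity density condition, and $\pO$ is unbounded.

\begin{definition}[Elliptic measure with pole at infinity]
For $L=-\dv A\nabla$ elliptic there is a positive solution of $L^TU=0$ in $\Omega$ that vanishes continuously on $\pO$, and it is unique up to a constant factor. The elliptic measure $\omega_L$ is defined, up to the same factor, by
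\begin{equation}\label{riesz}
\int\varphi\,d\omega_L=-\iint_\Omega A^T\nabla U\cdot\nabla\varphi\,dX,\qquad\varphi\in C_c^\infty(\ree).
\end{equation}
For the Laplacian we write $U_0$ and $\omega_0$. A nonzero Radon measure on $\pO$ is \emph{admissible} if it is doubling on balls centered on $\pO$ and satisfies \eqref{decay}.
\end{definition}

Unless otherwise stated, implicit constants depend only on $n$, the constants of $\Omega$, the admissibility constants of $\mu$, the order of differentiation, and the exponent $\Lambda$ of Definition \ref{beta.def}. We use the following notation.
\begin{itemize}
\item A ball $B$ whose center is not specified is centered on $\pO$. Its radius is $r(B)$, and $X_B\in B\cap\Omega$ is a point with $\delta(X_B)\approx r(B)$.
\item For $X\in\Omega$, $B_X$ is the ball of radius $\delta(X)$ centered at a nearest boundary point. We call $B(X,\delta(X)/10)$ a \emph{Whitney ball}.
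\item $I,J$ denote Whitney cubes of $\Omega$, with side $\ell(I)$ and center $X_I$, and $B_I=B_{X_I}$.
\item $\td\approx\delta$ is a regularized distance.
\item $\|f\|_{m,X}=\max_{j\le m}\delta(X)^j\sup_{B(X,\delta(X)/4)}|\nabla^jf|$.
\item $\qd$ is the quasihyperbolic distance, with length element $|dX|/\delta$, and $\BB(X,R)$ is the corresponding ball. This ball meets at most $e^{C(R+1)}$ Whitney cubes.
\end{itemize}
Since $\Omega$ is uniform,
\begin{equation}\label{qh}
\log\Big(1+\frac{|X-Y|}{\delta(X)}\Big)\le\qd(X,Y)\lesssim\log\Big(2+\frac{|X-Y|}{\min(\delta(X),\delta(Y))}\Big).
\end{equation}

\begin{definition}[Carleson conditions]\label{carl.def}
For a doubling measure $\nu$ on $\pO$ and $g\ge0$ on $\Omega$, let
\[
\|g\|_{\CC(\nu,r)}:=\sup_{r(B)\le r}\frac1{\nu(B)}\iint_{B\cap\Omega}g(X)^2\,\frac{\nu(B_X)}{\delta(X)^{n+1}}\,dX,\qquad \|g\|_{\CC(\nu)}:=\|g\|_{\CC(\nu,\infty)} .
\]
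We say that $g$ has \emph{vanishing trace} if $\|g\|_{\CC(\nu)}<\infty$ and $\|g\|_{\CC(\nu,r)}\to0$ as $r\to0$.

The operator $L$ is a (vanishing) \emph{Carleson perturbation of the Laplacian} if $g(X)=\sup_{B(X,\delta(X)/2)}|A-\Id|$ has finite norm (vanishing trace) for $\nu=\omega_0$. In a chord-arc domain, $L$ is a \emph{DKP operator} if $g(X)=\sup_{B(X,\delta(X)/2)}\delta|\nabla A|$ has finite norm for $\nu=\sigma$. The \emph{weak} DKP condition of \cite{BTZ} uses instead the $L^2$-averaged distance from $A$ to the constant matrices on Whitney regions.
\end{definition}

For $\nu=\sigma$ this is the usual Carleson norm of $g^2\delta^{-1}dX$. For $\nu=\omega_0$ it is, by Lemma \ref{cfms}, that of $g^2U_0\delta^{-2}dX$, as in \cite{AHMT,FP}. We write $h\in A_\infty(\nu)$, or $h\nu\in A_\infty(\nu)$, if $h$ satisfies a reverse H\"older inequality with respect to $\nu$ on all balls. The space $VMO(\nu)$ consists of the $BMO(\nu)$ functions whose mean oscillation on $B$ tends to zero uniformly with $r(B)$.

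\begin{definition}[$\beta$-numbers]\label{beta.def}
For a signed measure $\nu$, let $\|\nu\|_B$ be the supremum of $|\int f\,d\nu|$ over all $f$ on $\ree$ that vanish outside $B$ and satisfy $|f(X)-f(Y)|\le(|X-Y|/r(B))^{1/2}$. For $\mu$ doubling and $\Lambda\ge1$, put
\[
\beta(B):=\inf_{c\in\mathbb R}\frac{\|\mu-c\,\omega_0\|_B}{\mu(B)},\qquad\beta^*(X):=\sup_Be^{-\Lambda\qd(X,X_B)}\beta(B).
\]
\end{definition}

Clearly $\beta\lesssim1$, and $\beta(B)\lesssim\beta(B')$ if $B\subset B'$ and the radii are comparable. The balls $CB_I$ with a given side $\ell(I)=t$ have bounded overlap. Adding their test functions shows that the sum of $\|\nu\|_{CB_I}$ over those contained in $B$ is $\lesssim(r(B)/t)^{1/2}\|\nu\|_B$. Hence
\begin{equation}\label{sum}
\sum_{I:\,CB_I\subset B}\frac{\ell(I)}{r(B)}\,\|\nu\|_{CB_I}\lesssim_C\|\nu\|_B .
\end{equation}

\begin{lemma}\label{weights}
Let $\mu=h\,\omega_0$ with $h\in A_\infty(\omega_0)$, and let $\Lambda$ be large in terms of $\Omega$ and the doubling constant of $\mu$. Let $\nu$ be a doubling measure with $\omega_0\in A_\infty(\nu)$. Then $\|\beta^*\|_{\CC(\nu)}<\infty$. If $\log h\in VMO(\omega_0)$, then $\beta^*$ has vanishing trace. If $t=\|\log h\|_{BMO(\omega_0)}$ is small, then $\|\beta^*\|_{\CC(\nu)}\lesssim t^2$.
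\end{lemma}

\begin{proof}
By \cite{HK} there are finitely many systems of dyadic cubes on $\pO$ such that each surface ball lies in a cube of comparable size. For a cube $Q$ put $h_Q=\mu(Q)/\omega_0(Q)$ and
\[
b_Q=\max_{Q'\text{ child of }Q}\Big|\frac{h_{Q'}}{h_Q}-1\Big|,\qquad\Ent(Q)=\frac1{\mu(Q)}\int_Q\log\frac h{h_Q}\,d\mu .
\]
Let $E(r)$ be the supremum of $\Ent(Q)$ over $\ell(Q)\le r$. By Jensen's inequality, $(q-1)\Ent(Q)$ is at most the logarithm of the $\omega_0$-average of $(h/h_Q)^q$ over $Q$. So $E$ is bounded. By the John--Nirenberg inequality, $E(r)\to0$ as $r\to0$ in the $VMO$ case, and $E\lesssim t^2$ in the small $BMO$ case.

Pinsker's inequality and doubling give $b_Q^2\mu(Q)\lesssim\sum_{Q'}\mu(Q')\log(h_{Q'}/h_Q)$, where $Q'$ runs over the children of $Q$. The right side telescopes, so Jensen's inequality yields
\[
\sum_{Q\subset Q_0}b_Q^2\,\mu(Q)\lesssim\Ent(Q_0)\,\mu(Q_0).
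\]
Suppose that $B\cap\pO\subset Q$ with $\ell(Q)\approx r(B)$. Expand $h-h_Q$ in martingale differences. The difference attached to $Q'\subset Q$ has mean zero, and its $L^1(\omega_0)$ norm is at most $b_{Q'}\mu(Q')$. Therefore
\[
\beta(B)\mu(Q)\lesssim\sum_{Q'\subset Q}\Big(\frac{\ell(Q')}{\ell(Q)}\Big)^{1/2}b_{Q'}\,\mu(Q').
\]
By Cauchy--Schwarz the same inequality holds with $\beta(B)^2$ and $b_{Q'}^2$. Summing, we get
\[
\sum_{J\subset B}\beta(CB_J)^2\mu(B_J)\lesssim E(C'r(B))\,\mu(B).
\]

Next, $\beta^*(X_I)^2\lesssim\sum_Je^{-2\Lambda\qd(X_I,X_J)}\beta(CB_J)^2$ and $\mu(B_I)\lesssim e^{C\qd(X_I,X_J)}\mu(B_J)$. If $I$ meets $B$ and $J\not\subset2^mB$, then $\qd(X_I,X_J)\ge m\log2-C$ by \eqref{qh}. For large $\Lambda$ it follows that
\[
\|\beta^*\|_{\CC(\mu,r)}\lesssim\sum_{m\ge0}2^{-m}E(C2^mr).
\]
This proves the three assertions with $\mu$ in place of $\nu$.

Finally let $r(B)\le r$, $M=\|\beta^*\|_{\CC(\mu,Cr)}$, and $S=\sum_{I\cap B\ne\emptyset}\beta^*(X_I)^2\mathbf 1_{B_I}$. The John--Nirenberg lemma for Carleson sequences gives $\mu(\{S>\lambda\})\lesssim e^{-c\lambda/M}\mu(B)$. Since $\mu\in A_\infty(\nu)$, the same holds for $\nu$ with a smaller $c$. Integrating in $\lambda$ gives $\|\beta^*\|_{\CC(\nu,r)}\lesssim M$.
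\end{proof}

\section{Classical estimates and an approximate Green function}\label{s3}

We use the following standard facts. See \cite{AHMT,DFM} for finite poles; the passage to the pole at infinity is as in \cite{KT}.

\begin{lemma}\label{cfms}
For every elliptic $L$, the measure $\omega_L$ is doubling, and $U(X)\approx\delta(X)^{1-n}\omega_L(B_X)$. Moreover, $U(X)\lesssim(\delta(X)/r(B))^\gamma U(X_B)$ for $X\in B\cap\Omega$ and some $\gamma>0$. In particular $\omega_L$ is admissible.
\end{lemma}

Fix an admissible $\mu$. Let $\{\phi_I\}$ be a smooth Whitney partition of unity, and let $\xi_I$ be a standard bump supported in $B_I$ and equal to $1$ on $\frac12B_I$. Define
\[
U_1:=U_0\sum_Ic_I\phi_I,\qquad c_I:=\frac{\int\xi_I\,d\mu}{\int\xi_I\,d\omega_0}.
\]
For every constant $c$ we have $|c_I-c|\,\omega_0(B_I)\lesssim\|\mu-c\,\omega_0\|_{B_I}$. Since $U_0$ is harmonic, this gives
\begin{equation}\label{U1}
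\begin{gathered}
\|U_1\|_{m,X}\lesssim U_1(X)\approx\delta(X)^{1-n}\mu(B_X),\\
\|U_1-cU_0\|_{m,X}\lesssim\delta(X)^{1-n}\|\mu-c\,\omega_0\|_{CB_X},\qquad
\delta(X)^2\|\Delta U_1\|_{m,X}\lesssim\beta(CB_X)U_1(X).
\end{gathered}
\end{equation}
Summing over Whitney cubes,
\begin{equation}\label{int}
\iint_{B\cap\Omega}\Big(\frac{r(B)}{\delta}\Big)^{1/2}\frac{U_1}{\delta}\,dX\lesssim r(B)\,\mu(B).
\end{equation}
By \eqref{decay}, $U_1$ tends to zero at $\pO$. Also by \eqref{decay}, for each $M>1$ there is $L(M)$ such that every $X$ is within distance $\qd\le L(M)$ of points $X^\pm$ with
\begin{equation}\label{updown}
U_1\ge MU_1(X)\ \text{ on }\BB(X^+,1),\qquad U_1\le U_1(X)/M\ \text{ on }\BB(X^-,1).
\end{equation}

The function $U_1$ may have local extrema, so it need not solve any elliptic equation. The next lemma removes them.

\begin{lemma}\label{U2}
There are $\eta\approx1$ and a smooth function $U_2$ on $\Omega$ with the following properties.
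\begin{enumerate}
\item $U_2\approx U_1$ and $\|U_2\|_{m,X}\lesssim U_1(X)$.
\item $\Delta U_2=0$ on $\{\td|\nabla U_2|<\eta U_2\}$.
\item For each $\tau\in(0,1)$ there is $\eta_\tau\in(0,\eta)$ such that $\{\td|\nabla U_2|\le2\eta_\tau U_2\}$ occupies at most a fraction $\tau$ of each Whitney ball.
\item For each $\eps>0$ there are $R_\eps$ and $\beta_\eps\in(0,\eps)$ with this property: if $\beta(B)\le\beta_\eps$ whenever $\qd(X,X_B)\le R_\eps$, then
\[
\|U_2-U_1\|_{2,X}+\delta(X)^2\|\Delta U_1\|_{0,X}\le\eps U_1(X).
\]
\end{enumerate}
The numbers $\eta_\tau$, $R_\eps$ and $\beta_\eps$ depend on $\mu$ only through its admissibility constants.
\end{lemma}

\begin{proof}
Let $\Theta$ be smooth on $\ree$, with $0\le\Theta(p)\le|p|$, $\Theta(p)=0$ for $|p|\le\eta$, and $\Theta(p)=|p|$ for $|p|\ge2\eta$. For a large $K$ we solve
\begin{equation}\label{drift}
\Delta u=K\,\frac{u-U_1}{u+U_1}\;\Theta\Big(\frac{\td\,\nabla u}{u}\Big)\frac u{\td^2}.
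\end{equation}
This equation has the form $\Delta u=b\cdot\nabla u$, where $|b|\le K/\td$ and $b$ is continuous in $(X,u,\nabla u)$ for $u>0$. Let $\Omega_j\Subset\Omega$ be smooth domains exhausting $\Omega$. The maximum principle, $W^{2,p}$ estimates and Schauder's fixed point theorem give a positive solution in $\Omega_j$ with $u=U_1$ on $\partial\Omega_j$. Extend it by $U_1$ to $\Omega$.

Let $L_0=L(4)$ in \eqref{updown}. Choose $C_1\ge4$ so that $C_1^{-1}\le U_1/U_1(X)\le C_1$ on $\BB(X,L_0+1)$ for all $X$. We show that, for $\eta$ small and $K$ large,
\begin{equation}\label{apriori}
(8C_1)^{-1}\le u/U_1\le8C_1 .
\end{equation}

Suppose that the maximum $M$ of $u/U_1$ exceeds $8C_1$, and is attained at $X$. Put $v=u/(MU_1(X))$. Then $v(X)=1$, $v\le C_1$ on $\BB(X,L_0+1)$, and $v\le1/4$ on $\BB(X^-,1)$. At a point of $\BB(X,L_0+1)$ where $v>1/4$ we have $u>2U_1$, so the point lies in $\Omega_j$. If also $\td|\nabla v|\ge2\eta C_1$ there, then
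\begin{equation}\label{sub}
\Delta v\ge\tfrac13K|\nabla v|/\td .
\end{equation}

Join $X^-$ to $X$ by points $Z_0,\dots,Z_q$ of a geodesic, with $|Z_{i+1}-Z_i|\le\delta(Z_i)/20$ and $q\le q_0\lesssim L_0$. Fix a smooth function $g$ on $[1,3]$ with $g'>0$, $g(1)=0$, $g(2)=1/(4q_0)$ and $g(3)=C_1$. Suppose that $v\le\lambda$ on $B(Z_i,s)$, where $s=\delta(Z_i)/10$ and $\lambda\ge1/4$. Compare $v$ with $\lambda+g(|\cdot-Z_i|/s)$ on the annulus $B(Z_i,3s)\setminus B(Z_i,s)$. At a positive maximum of the difference we would have $v>1/4$, $\td|\nabla v|\gtrsim\min g'$, and $\td^2\Delta v\lesssim\|g\|_{C^2}$. This contradicts \eqref{sub} if $\eta$ is small and $K$ is large. Hence $v\le\lambda+1/(4q_0)$ on $B(Z_i,2s)$, which contains the Whitney ball at $Z_{i+1}$. After $q$ steps we get $v(X)\le1/2$, a contradiction.

For the lower bound, let $M<1/(8C_1)$ be the minimum of $u/U_1$, and define $v$ in the same way. Now $v\ge4$ on $\BB(X^+,1)$. Where $v<4$ we have $u<U_1/2$, so \eqref{sub} is replaced by $\Delta v\le-\frac13K|\nabla v|/\td$. The barriers $\lambda-g$ with $\lambda\le4$ give $v(X)\ge4-1/4$, again a contradiction. This proves \eqref{apriori}.

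Interior estimates now bound all derivatives of $u$, and a subsequence converges to a solution $U_2$ of \eqref{drift} in $\Omega$. Properties (1) and (2) follow. By \eqref{updown} and \eqref{apriori}, each $X$ is within distance $L_1$ of a point where $U_2\le U_2(X)/2$. Here $L_1$ does not depend on $\eta$ or $K$. So we may also require $\eta$ to be so small that $\td|\nabla U_2|\ge3\eta U_2$ somewhere in each $\BB(X,L_1)$.

Suppose that (3) fails for a sequence of domains, measures and points $X$. Rescale so that $\delta(X)=U_2(X)=1$. A subsequence converges smoothly on a connected open set $O$ that contains the Whitney ball and a point where the limit $u$ is at most $1/2$. Thus $u$ is not constant, and its critical set has positive measure. Also, $u$ is harmonic on $\{|\nabla u|<\eta'\}$ for some $\eta'>0$. By analyticity, $\nabla u$ vanishes on a component of this open set. That component is then closed in $O$, so $u$ is constant. This contradiction proves (3).

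For (4), the function $w=U_2/U_1-1$ is bounded, and it solves
\[
\mathcal Lw:=-\Delta w-2\nabla\log U_1\cdot\nabla w+Qw=(1+w)\frac{\Delta U_1}{U_1},\qquad Q=\frac{K\,\Theta(\td\nabla U_2/U_2)\,U_2}{\td^2(U_1+U_2)} .
\]
We have $0\le Q\lesssim\delta^{-2}$. By the choice of $\eta$, $Q\gtrsim\delta^{-2}$ on a ball of radius $\approx\delta$ in each $\BB(Y,L_1+1)$. Let $S$ be the supremum of $|w|$ on $\BB(Y,L_1+2)$, and suppose that $\delta^2|\Delta U_1|\lesssim\beta_\eps U_1$ there. Then $S\mp w\ge0$ and $\mathcal L(S\mp w)\ge QS-C\beta_\eps\delta^{-2}$. The quantitative strong maximum principle gives
\[
|w(Y)|\le(1-c)S+C\beta_\eps .
\]
By \eqref{U1} we may iterate this inequality, and we obtain $|w|\lesssim e^{-cR_\eps}+\beta_\eps$ near $X$. Interpolation with the bounds in (1) finishes the proof.
\end{proof}

Small errors will be removed by changing the coefficients only where the gradient is not small. The next lemma shows that any set of nearly full measure is enough for this. Put $p=2n+2$.

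\begin{lemma}\label{absorb}
For every $\Lambda'\ge1$ there is $\tau=\tau(n,\Lambda')>0$ with the following property. Let $\theta\in C^\infty(\Omega;[0,1])$ satisfy $\|\theta\|_{2,X}\le M$ for all $X$. Suppose that $\{\theta<1\}$ occupies at most a fraction $\tau$ of each Whitney ball. Let $f\in C_c^\infty(\BB(X,R))$ have integral zero. Then there are $H\in C^2(\Omega)$ and a field $F\in C^1(\Omega)$, vanishing where $\theta=0$, such that
\[
-\iint_\Omega(\nabla H+F)\cdot\nabla\varphi=\iint f\varphi\qquad\text{for all }\varphi\in C_c^\infty(\ree).
\]
Moreover, for $m=0,1$ and all $Y\in\Omega$,
\[
\|H\|_{m+1,Y}+\delta(Y)\|F\|_{m,Y}\le C(n,\Lambda',M,R)\,e^{-\Lambda'\qd(X,Y)}\,\delta(X)^2N_m(f),
\]
where $N_0(f)=\delta(X)^{-(n+1)/p}\|f\|_{L^p}$ and $N_1(f)=\sup|f|+\delta(X)\sup|\nabla f|$.
\end{lemma}

\begin{proof}
Normalize $\delta(X)=1$. Using a chain of balls and Bogovskii's operator, write $f$ as the divergence of a bounded sum of fields, each supported in a Whitney ball. Their $C^{m,1/2}$ norms are $\lesssim N_m(f)$.

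Let $G$ be a field supported in a Whitney ball $P$. Let $v$ be the Newtonian potential with $\Delta v=\dv((1-\theta)G)$. Let $\chi$ be a cutoff equal to $1$ on $2P$ and supported in $3P$. Then
\[
\dv G=\Delta(\chi v)+\dv(\theta G)-f',\qquad f'=2\nabla\chi\cdot\nabla v+v\Delta\chi .
\]
The function $f'$ has integral zero and is supported in $3P\setminus2P$. Since $(1-\theta)G$ vanishes outside a set of measure $\tau|P|$, we have $|\nabla^jf'|\lesssim_j\tau\,r(P)^{-1-j}\sup|G|$. So $-f'$ is the divergence of a sum of $C(n)$ fields supported in Whitney balls that meet $4P$. Their scale invariant $C^2$ norms are at most $C(n)\tau\sup|G|$.

Put $\chi v$ into $H$, put $\theta G$ into $F$, and repeat with the new fields. The fields produced at step $k\ge1$ are supported in $\BB(X,R+C+Ck)$, and the sum of their norms is $\lesssim(C(n)\tau)^kN_0(f)$. By Schauder estimates, the series for $H$ and $F$ converge with the stated bounds if $\tau$ is small. Every term has compact support in $\Omega$, and the series for $\nabla H$ and $F$ also converge in $L^1(\Omega)$. This gives the identity for all $\varphi\in C_c^\infty(\ree)$.
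\end{proof}

\section{A local quantitative estimate on the coefficients}\label{s4}

The results of the introduction all follow from the next theorem. It does not assume absolute continuity.

\begin{theorem}\label{quant}
Let $\mu$ be admissible and $\Lambda\ge1$. There is a symmetric elliptic matrix $A\in C^1(\Omega)$ such that $\mu$ is the elliptic measure of $-\dv A\nabla$ and
\[
\kappa_A(X)\le C\beta^*(X),\qquad X\in\Omega .
\]
The constant $C$ and the ellipticity of $A$ depend only on $n$, $\Lambda$, the constants of $\Omega$, and the admissibility constants of $\mu$.
\end{theorem}

The proof occupies this section. Let $\tau$ be given by Lemma \ref{absorb} for $\Lambda'=\Lambda+C_2$. Here $C_2$ is large compared with the growth rate of quasihyperbolic balls and with the Lipschitz constant of $\log U_1$ for $\qd$. We choose small parameters in the order
\[
\varrho,\quad\rho,\quad a_0,\quad\eps,\quad d,\quad r,\quad r'.
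\]
Implicit constants may depend on $\varrho$, $\rho$ and $a_0$ once these are fixed. They never depend on $\eps,d,r,r'$. Constants that depend on these last four parameters are written $C_\eps$ or $c_\eps$.

\subsection{A decomposition of test functions}

A \emph{port} is a ball $P=B(X_P,\varrho\,\delta(X_P))$ such that $\td|\nabla U_2|\ge\eta_{1/2}U_2$ at $X_P$. Fix $\varrho$ so small that on $10P$ both $U_2$ and $\nabla U_2$ differ from their values at $X_P$ by at most a tenth of the size of those values. By Lemma \ref{U2}, every Whitney ball contains the center of a port, and every point of $\supp\Delta U_2$ is the center of a port. A \emph{bump} in $P$ is a smooth probability density supported in $P$, with the natural bounds on its derivatives.

For $l\in\mathbb Z$, let $\{x_i\}_{i\in\mathcal N_l}$ be a maximal $\rho^l$-separated subset of $\pO$. For $i\in\mathcal N_l$ put $s_i=\rho^l$ and $B_i=B(x_i,3s_i)$. Choose smooth functions $\Xi_i\ge0$ on $\ree$, supported in $B_i$, with $|\nabla^m\Xi_i|\lesssim s_i^{-m}$ and $\Xi_i\gtrsim1$ on $B(x_i,2s_i)$. We require that $\chi_l:=\sum_{i\in\mathcal N_l}\Xi_i$ be at most $1$, and equal to $1$ within distance $\rho^l$ of $\pO$. Choose a port $P_i$ whose center $X_i$ lies in the Whitney ball at $X_{B_i}$, and a bump $\pi_i$ in it. We call $i$ a \emph{hub}.

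An \emph{edge} is a pair $(i,j)\in\mathcal N_l\times\mathcal N_{l+1}$ with $B_i\cap B_j\neq\emptyset$. By \eqref{decay} and \eqref{U1} we can fix $\rho\le1/10$ so that
\[
U_2(X_i)\ge4U_2(X_j)\qquad\text{for every edge }(i,j).
\]
Put $\mu_{ij}=\int\Xi_i\Xi_j\,d\mu$. An edge is \emph{solid} if $|x_i-x_j|\le3s_i/2$. In that case $\mu_{ij}\gtrsim\mu(B_i)$.

Two hubs at bounded distance $\qd$ are joined by a bounded chain of solid edges. Indeed, each $j\in\mathcal N_{l+1}$ has a parent $i\in\mathcal N_l$ with $|x_i-x_j|\le s_i$. After boundedly many generations the two hubs have ancestors $j,j'\in\mathcal N_{l+1}$ with $|x_j-x_{j'}|\le5\rho^{l+1}$. The parent of $j$ is joined to both of these by solid edges.

For $i\in\mathcal N_l$ let $\Upsilon_i=\Xi_i(1-\chi_{l+1})$. In $\Omega$ this function is supported within bounded distance $\qd$ of $X_i$. For $\varphi\in C_c^\infty(\ree)$ write $\varphi_i=\iint\varphi\,\pi_i$. Then
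\begin{equation}\label{LP}
\varphi=\sum_{(i,j)}\Xi_i\Xi_j(\varphi_j-\varphi_i)+\sum_i\Upsilon_i(\varphi-\varphi_i)\qquad\text{on }\overline\Omega .
\end{equation}
To see this, put $\Phi_l=\sum_{\mathcal N_l}\Xi_i\varphi_i$. Since $\chi_l=1$ on $\supp\chi_{l+1}$, the edges between $\mathcal N_l$ and $\mathcal N_{l+1}$ contribute $\Phi_{l+1}-\chi_{l+1}\Phi_l$. The hubs in $\mathcal N_l$ contribute $(\chi_l-\chi_{l+1})\varphi-(1-\chi_{l+1})\Phi_l$. The total is $\Phi_{l+1}-\Phi_l+(\chi_l-\chi_{l+1})\varphi$, which telescopes to $\varphi$ both in $\Omega$ and on $\pO$.

\subsection{The background potential and its residual}

Let $L_2$ be a large constant, depending on $\rho$ and $\varrho$, that bounds the distances occurring in the proof of Claim \ref{residual}. Let $R=\max(R_\eps,L_2,1/\eps)+1$, and define
\[
D(X):=\inf\{\qd(X,X_B):\beta(B)>\beta_\eps\},
\]
with $D\equiv\infty$ if there is no such ball. The conclusion of Lemma \ref{U2}(4) holds wherever $D\ge R$.

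Choose smooth functions $a:\Omega\to[a_0,1]$ and $\zeta:\Omega\to[0,1]$, and a number $R'\le C_\eps$, such that
\[
a=a_0,\ \ \zeta=1\ \text{ on }\{D\le2R+L_2\},\qquad a=1,\ \ \zeta=0\ \text{ on }\{D\ge R'\},
\]
and $\delta^m|\nabla^m\log a|\lesssim\eps$, $\delta^m|\nabla^m\zeta|\lesssim1$ for $m\ge1$. They are obtained by smoothing Lipschitz functions of $D$. Define
\[
U_3:=a\big(U_1+\zeta(U_2-U_1)\big).
\]
Then $U_3\approx aU_1$, and
\begin{equation}\label{U3}
|U_3-aU_2|+\delta|\nabla U_3-a\nabla U_2|\lesssim\eps U_3\ \text{ in }\Omega,\qquad\delta^2|\Delta U_3|\lesssim\eps U_3\ \text{ on }\{D\ge R\}.
\end{equation}
Note also that
\begin{equation}\label{zone}
\beta^*\ge c_\eps\quad\text{on }\{D\le R'+C\}.
\end{equation}

The failure of $U_3$ to be the Green function of $\mu$ is measured by
\[
\mathcal R(\varphi):=\int\varphi\,d\mu+\iint_\Omega\nabla U_3\cdot\nabla\varphi .
\]
We decompose $\mathcal R$ into two kinds of terms.

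An \emph{error} is a functional $\varphi\mapsto\sum_f\iint f\varphi$ of the following form. Each $f$ is smooth, has integral zero, and is supported in some $\BB(X_f,C)$. Each Whitney cube contains boundedly many of the points $X_f$. Finally, with $N_0,N_1$ as in Lemma \ref{absorb},
\begin{equation}\label{error}
\delta(X_f)^2N_0(f)\lesssim\eps\,U_3(X_f),\qquad\delta(X_f)^2N_1(f)\le C_\eps\,\beta^*(X_f)\,U_3(X_f).
\end{equation}

A \emph{link} $e$ consists of two ports $P_e^\pm$ at bounded distance $\qd$, bumps $\pi_e^\pm$ in them, and a number $J_e\ge0$. We require that $U_2(X_{P_e^+})\ge4U_2(X_{P_e^-})$, and that $J_e\lesssim\delta^{n-1}U_1$ on the ports.

\begin{claim}\label{residual}
If $a_0$ is small, independently of $\eps$, then there is a family of links such that
\[
\mathcal R(\varphi)=\sum_eJ_e\iint(\pi_e^--\pi_e^+)\varphi+\text{an error}.
\]
The links lie in $\{D\le R'+C\}$, and boundedly many of them meet each Whitney cube.
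\end{claim}

\begin{proof}
In this proof no implicit constant depends on $a_0$. Put $a_i=a(X_i)$ and
\[
b_{ij}:=a_i\mu_{ij}+\iint_\Omega\nabla U_3\cdot\nabla(\Xi_i\Xi_j).
\]
Inserting \eqref{LP} in the definition of $\mathcal R$ gives
\begin{equation}\label{Rsum}
\mathcal R(\varphi)=\sum_{(i,j)}(1-a_i)\mu_{ij}(\varphi_j-\varphi_i)+\sum_i\mathcal R_i(\varphi),
\end{equation}
where
\[
\mathcal R_i(\varphi)=\sum_jb_{ij}(\varphi_j-\varphi_i)-\iint\Upsilon_i\,\Delta U_3\,(\varphi-\varphi_i).
\]
The sums converge absolutely by \eqref{int}. Indeed, the terms at $i$ are $\lesssim_\varphi s_i\mu(B_i)$, and they vanish unless $B_i$ lies in a fixed bounded set. The nonzero terms of the first sum in \eqref{Rsum} are links.

Call $i$ a \emph{core} hub if $D(X_i)\le2R$. We first show that
\begin{equation}\label{bij}
|b_{ij}|\lesssim a_i\mu(B_i)\ \text{ for all }i,\qquad|b_{ij}|\lesssim\eps\,a_i\mu(B_i)\ \text{ if $i$ is not a core hub}.
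\end{equation}
For any constant $c$, the Riesz formula \eqref{riesz} for $U_0$ gives
\[
\mu_{ij}+\iint\nabla U_1\cdot\nabla(\Xi_i\Xi_j)=\int\Xi_i\Xi_j\,d(\mu-c\,\omega_0)+\iint\nabla(U_1-cU_0)\cdot\nabla(\Xi_i\Xi_j).
\]
By \eqref{U1} and \eqref{sum}, the right side is $\lesssim\|\mu-c\,\omega_0\|_{CB_i}$. Hence
\begin{equation}\label{bij2}
|b_{ij}|\lesssim a_i\,\beta(CB_i)\,\mu(B_i)+\frac1{s_i}\iint_{B_i\cap\Omega}|\nabla U_3-a_i\nabla U_1| .
\end{equation}
Let $Y\in B_i\cap\Omega$ and $t=\qd(X_i,Y)$. Then $t\lesssim\log(6s_i/\delta(Y))$ by \eqref{qh}, and $|a(Y)/a_i-1|\lesssim\eps te^{C\eps t}$. So for small $\eps$ the integrand in \eqref{bij2} is $\lesssim a_i(s_i/\delta)^{1/2}U_1/\delta$.

Suppose that $i$ is not a core hub. Then $\|U_2-U_1\|_{1,Y}\le\eps U_1(Y)$ if $t\le R$, while $1\le\eps t$ if $t>R$. So the integrand is
\[
\lesssim\eps\,a_i(1+t)e^{C\eps t}\,U_1/\delta\lesssim\eps\,a_i(s_i/\delta)^{1/2}\,U_1/\delta .
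\]
Also $\beta(CB_i)\le\eps$. Now \eqref{bij} follows from \eqref{int}.

Next we show that the terms $\mathcal R_i$ of the non-core hubs form an error. We have $\mathcal R_i(\varphi)=\iint f_i\varphi$ with
\[
f_i=\sum_jb_{ij}(\pi_j-\pi_i)-\Upsilon_i\Delta U_3+\pi_i\iint\Upsilon_i\Delta U_3 .
\]
The first bound in \eqref{error} follows from \eqref{U3} and \eqref{bij}. If $D(X_i)\le R'+L_2$, the second follows from \eqref{zone}.

Otherwise $a_i=1$, and $\Delta U_3=\Delta U_1$ on $\supp\Upsilon_i$, where \eqref{U1} applies. It remains to bound the integral in \eqref{bij2}. Its integrand is $\lesssim U_1/\delta$ and is supported in $\{D\le R'\}$. If a Whitney cube $I$ meets this set, then a ball $B$ with $\beta(B)>\beta_\eps$ and $r(B)\ge c_\eps\ell(I)$ lies in $C_\eps B_I$. Hence $\mu(B_I)\le C'_\eps\|\mu-c\,\omega_0\|_{C_\eps B_I}$ for every $c$. By \eqref{sum},
\[
\frac1{s_i}\iint_{B_i\cap\{D\le R'\}}\frac{U_1}\delta\le C''_\eps\,\beta(C''_\eps B_i)\,\mu(B_i)\le C'''_\eps\,\beta^*(X_i)\,\mu(B_i).
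\]
This gives the second bound in \eqref{error}.

Finally let $i$ be a core hub. On $\BB(X_i,L_2)$ we have $a=a_0$ and $U_3=a_0U_2$. Cover the support of $-\Upsilon_i\Delta U_3$ by boundedly many balls $\frac12P$, with $P$ a port. Split the function by a partition of unity, and add and subtract a multiple of a bump in each port. This writes it as a bounded sum of terms $\pm J\pi$, where $\pi$ is a bump in a port $P$ and $0\le J\lesssim a_0\mu(B_i)$.

By \eqref{updown}, there are hubs $i^\pm$ at bounded distance from $P$ with $U_2(X_{i^+})\ge4U_2(X_P)$ and $U_2(X_{i^-})\le U_2(X_P)/4$. Write
\begin{align*}
J\iint\pi(\varphi-\varphi_i)&=J\iint(\pi-\pi_{i^+})\varphi+J(\varphi_{i^+}-\varphi_i),\\
-J\iint\pi(\varphi-\varphi_i)&=J\iint(\pi_{i^-}-\pi)\varphi+J(\varphi_i-\varphi_{i^-}).
\end{align*}
The first terms on the right are links. What is left of $\mathcal R_i$ is a bounded sum of differences of values at nearby hubs, with coefficients $O(a_0\mu(B_i))$. Expand these differences along chains of solid edges in $\BB(X_i,L_2)$.

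After doing this for all core hubs, each solid edge $(i',j')$ that was used has total coefficient $(1-a_0)\mu_{i'j'}+O(a_0\mu(B_{i'}))$. This is positive if $a_0$ is small, so these edges are still links.
\end{proof}

We now fix $a_0$. From here on $U_3\approx U_1$.

\subsection{Realizing the links by thin wires}

A link transports flux towards a higher potential, but there may be no path between its ports along which $U_3$ increases. We create one by changing $U_3$ near a curve.

\begin{claim}\label{wires}
There are a smooth function $\psi$ and a smooth field $W$, both supported in $\{D\le R'+C\}$, with the following properties.
\begin{enumerate}
\item $-\iint(\nabla\psi+W)\cdot\nabla\varphi=\sum_eJ_e\iint(\pi_e^--\pi_e^+)\varphi+{}$an error.
\item $\|\psi\|_{2,X}+\delta(X)\|W\|_{1,X}\le C_\eps U_3(X)$.
\item $W\cdot\nabla(U_3+\psi)\gtrsim|W|\,U_3/\delta$.
\item $|\psi|+\delta|\nabla\psi|\le\eps U_3$ outside a locally finite union of disjoint compact sets $K_e\subset\Omega$.
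\item There is a smooth $\theta_1:\Omega\to[0,1]$ that vanishes on every $K_e$, satisfies $\|\theta_1\|_{2,X}\lesssim1$, and is such that $\{\theta_1<1\}$ occupies at most a fraction $\tau/2$ of each Whitney ball.
\end{enumerate}
\end{claim}

\begin{proof}
When discussing a link $e$ we rescale so that $\delta\approx1$ and $U_3\approx1$ near it. All estimates are uniform in $e$. By \eqref{zone}, the second condition in \eqref{error} only asks for a bound $C_\eps$ here. In particular the links with $J_e<\eps$ form an error, and we discard them.

\smallskip
\emph{The arcs.} Let $v^\pm$ be the unit vector in the direction of $\nabla U_2$ at the center of $P_e^\pm$. By \eqref{U3}, on $10P_e^\pm$ the derivative of $U_3$ is $\gtrsim1$ in every direction within angle $\pi/4$ of $v^\pm$. Also $\inf_{10P_e^+}U_3\ge2\sup_{10P_e^-}U_3$.

Choose a smooth embedded arc $\Gamma=\Gamma_e:[0,\ell]\to\Omega$, parametrized by arclength, whose endpoints are within $r(P_e^\pm)/4$ of
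\[
X_{P_e^-}+4r(P_e^-)v^-\qquad\text{and}\qquad X_{P_e^+}-4r(P_e^+)v^+,
\]
respectively. We require that it begin and end with straight pieces of length $r(P_e^\mp)$ whose directions are within $\pi/8$ of $v^\mp$. Up to similarity there are only finitely many Harnack chains of Whitney cubes of bounded length, and the end conditions leave room for perturbation. So finitely many arcs suffice, up to similarity. In particular the length and the derivatives of $\Gamma$ are bounded, $\delta\approx1$ on $\Gamma$, and $|\Gamma(s)-\Gamma(t)|\gtrsim|s-t|$.

Enumerate the links, and translate the arcs one at a time by small vectors, of length at most a quarter of the radius of either port. Each arc has boundedly many neighbors. The translations that bring it within distance $d_1$ of a given neighbor lie in the $d_1$-neighborhood of a Lipschitz image of a square. That neighborhood has measure $O(d_1^{\,n-1})$. Since $n\ge2$, we can arrange that distinct arcs are at distance $\gtrsim1$ from each other.

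Let $\theta_1$ vanish within distance $d_0$ of the arcs and equal $1$ beyond distance $2d_0$. For a small $d_0$, independent of $\eps$, it has the bounds required in (5). The set $K_e$ will be the closed $d$-neighborhood of $\Gamma_e$, with $d\ll d_0$.

The function $U_3\circ\Gamma$ has derivative $\gtrsim1$ on both straight pieces, and it is at least twice as large on the last piece as on the first. So there is a smooth function $g=g_e$, with bounded derivatives and supported at distance $\gtrsim1$ from $0$ and $\ell$, such that
\begin{equation}\label{offset}
(U_3\circ\Gamma+g)'\gtrsim1\qquad\text{on }[0,\ell].
\end{equation}
Let $\Sigma=\bigcup_e\Gamma_e(\supp g_e)$. The endpoints of all the arcs are at distance $\gtrsim1$ from $\Sigma$.

\smallskip
\emph{The ends.} The segments from $P_e^-$ to $\Gamma(0)$ make an angle less than $\pi/6$ with $v^-$. Some of them pass close to $\Sigma$, and we discard those. The radial projection from $\Gamma(0)$ of the nearby part of $\Sigma$ has bounded length on the sphere $S^n$. So the points $Y\in P_e^-$ whose segment comes within $3d$ of $\Sigma$ form a set of measure $O(d^{\,n-1})$.

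Multiply $\pi_e^-$ by a cutoff and renormalize. We obtain a smooth probability density $\tilde\pi^-$, supported on points whose segments stay at distance at least $2d$ from $\Sigma$, with $\|\tilde\pi^--\pi_e^-\|_{L^p}\lesssim d^{1/p}$. Define $\tilde\pi^+$ in the same way, using the segments from $\Gamma(\ell)$ to $P_e^+$. Fix $d$ so that $d^{1/p}\le\eps$.

\smallskip
\emph{The potential.} Let $O(s):\mathbb R^n\to\Gamma'(s)^\perp$ be a smooth family of isometries with bounded derivatives. Put $\Gamma_z(s)=\Gamma(s)+O(s)z$. Let $dz$ denote normalized surface measure on the sphere $\{|z|=r\}\subset\mathbb R^n$. Define
\[
\psi^0(X)=\frac1{\lambda_r}\int\!\!\int\frac{g(t)\,dz'\,dt}{|X-\Gamma_{z'}(t)|^{n-1}},\qquad\lambda_r=\int_{-1}^1\!\int\frac{dz'\,du}{(u^2+|z-z'|^2)^{(n-1)/2}} .
\]
The number $\lambda_r$ does not depend on $z$. It is comparable to $\log(1/r)$ if $n=2$, and to $r^{2-n}$ if $n>2$. Thus $\lambda_r\to\infty$ as $r\to0$. Hence $\psi^0$ tends to zero, with all its derivatives, at distance at least $d/2$ from $\Gamma(\supp g)$. We show that
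\begin{equation}\label{tang}
\frac d{ds}\psi^0(\Gamma_z(s))=g'(s)+o(1)\qquad\text{as }r\to0,
\end{equation}
uniformly in $s$ and $z$.

Substitute $t=s+u$, and put $Z=\Gamma_z(s)-\Gamma_{z'}(s+u)$ and $w=(u^2+|z-z'|^2)^{1/2}$. In the orthonormal frame $(\Gamma'(s),O(s))$, the vector $Z$ has coordinates $(-u,z-z')+E$. By Taylor's formula,
\[
|E|+|\partial_sE|\lesssim u^2+r|u|\le w(|u|+r).
\]
Since $\Gamma$ is embedded, $|Z|\approx w$ for small $r$. It follows that
\[
\big||Z|^{1-n}-w^{1-n}\big|+\big|\partial_s|Z|^{1-n}\big|\lesssim w^{1-n}(|u|+r).
\]
These kernels are integrable, so we may differentiate under the integral sign. We obtain
\[
\frac d{ds}\psi^0(\Gamma_z(s))=\frac1{\lambda_r}\int_{|u|\le C}\int w^{1-n}\big(g'(s)+O(|u|+r)\big)\,dz'\,du .
\]
As $r\to0$, the measures $\lambda_r^{-1}w^{1-n}dz'du$ concentrate at $u=0$ and their mass tends to $1$. This proves \eqref{tang}.

\smallskip
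\emph{The current.} Let $\chi$ be a fixed cutoff, equal to $1$ on a neighborhood of $\Gamma$ of width $\approx1$. For a dimensional constant $c_n>0$ and $q=c_ng/\lambda_r$, we have
\[
-\iint\nabla(\chi\psi^0)\cdot\nabla\varphi=-\int\!\!\int q(t)\varphi(\Gamma_z(t))\,dz\,dt+\iint f'\varphi,
\]
where $f'=2\nabla\chi\cdot\nabla\psi^0+\psi^0\Delta\chi$ is $O(1/\lambda_r)$ in $C^1$. Put $j(t)=J_e+\int_0^tq$. Since $J_e\ge\eps$, we have $j>0$ for small $r$.

A current of strength $j$ along an oriented curve $c$ is the vector measure $\int j\,c'(t)\delta_{c(t)}\,dt$. Let $W^0$ be the sum of the following three currents, averaged over $z$:
\begin{itemize}
\item strength $j(0)$ along the segment from $Y$ to $\Gamma_z(0)$, averaged with $\tilde\pi^-(Y)\,dY$;
\item strength $j(t)$ along $\Gamma_z$;
\item strength $j(\ell)$ along the segment from $\Gamma_z(\ell)$ to $Y$, averaged with $\tilde\pi^+(Y)\,dY$.
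\end{itemize}
Integrate by parts along $\Gamma_z$. The endpoint terms cancel against those of the segments, and the term with $j'=q$ cancels the charge of $\psi^0$. Therefore
\begin{equation}\label{wireid}
-\iint\big(\nabla(\chi\psi^0)+W^0\big)\cdot\nabla\varphi=\iint\big(J_e\tilde\pi^--j(\ell)\tilde\pi^++f'\big)\varphi .
\end{equation}

\smallskip
\emph{Smoothing.} Let $\psi_e$ and $W_e$ be the convolutions of $\chi\psi^0$ and $W^0$ with a nonnegative mollifier of radius $r'\ll r$. Put $\psi=\sum\psi_e$ and $W=\sum W_e$. They satisfy \eqref{wireid} with the density on the right mollified. That density has integral zero, and it differs from $J_e(\pi_e^--\pi_e^+)$ by $O(\eps)$ in $L^p$ when $r$ and $r'$ are small. This proves (1). Properties (2), (4) and (5) are clear for small $r$.

The field $W_e$ is a positive superposition of currents along the curves above, translated by vectors of length at most $r'$. For (3) it suffices to show that $U_3+\psi$ has derivative $\gtrsim1$ along each translated curve. The segments stay at distance at least $d$ from $\Sigma$, so $\nabla\psi=o(1)$ on them, while $U_3$ has derivative $\gtrsim1$.

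On the curves $\Gamma_z$, the other arcs contribute $o(1)$, and we use \eqref{offset} and \eqref{tang}. Here $\psi^0$ is the single layer potential of a smooth density on a smooth tube. It is therefore $C^{1,1/2}$ up to the tube from each side, and only its normal derivative jumps. So \eqref{tang} survives translation and mollification if $r'$ is small in terms of $r$. This proves (3).
\end{proof}

\subsection{The matrix $A$}

\begin{proof}[Proof of Theorem \ref{quant}]
By Claims \ref{residual} and \ref{wires},
\[
\int\varphi\,d\mu=-\iint\big(\nabla(U_3+\psi)+W\big)\cdot\nabla\varphi+\sum_f\iint f\varphi,
\]
where the last sum is an error. Let $\theta_2$ be a smooth function of $\td|\nabla U_2|/U_2$ that vanishes when this ratio is at most $\eta_{\tau/2}$, and equals $1$ when it is at least $2\eta_{\tau/2}$. The function $\theta=\theta_1\theta_2$ satisfies the hypotheses of Lemma \ref{absorb}, with $M$ independent of $\eps$. By \eqref{U3} and Claim \ref{wires}(4),
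\[
|\nabla(U_3+\psi)|\gtrsim U_3/\delta\qquad\text{on }\supp\theta .
\]

Apply Lemma \ref{absorb} to each $f$ and add the results. We have
\[
U_3(X_f)\lesssim e^{C\qd(X,X_f)}U_3(X),\qquad\beta^*(X_f)\le e^{\Lambda\qd(X,X_f)}\beta^*(X),
\]
where $C$ depends only on $n$, $\Omega$ and the admissibility constants. By \eqref{error} and the choice of $\Lambda'$, the sums $H$ and $F$ satisfy
\begin{equation}\label{HF}
\|H\|_{1,X}+\delta\|F\|_{0,X}\lesssim\eps U_3(X),\qquad\|H\|_{2,X}+\delta\|F\|_{1,X}\le C_\eps\beta^*(X)U_3(X).
\end{equation}
The same bounds hold for the sums of absolute values, so \eqref{int} justifies termwise integration. Define
\[
U:=U_3+\psi+H,\qquad V:=\nabla U+W+F .
\]
Then
\begin{equation}\label{flux}
-\iint_\Omega V\cdot\nabla\varphi=\int\varphi\,d\mu\qquad\text{for all }\varphi\in C_c^\infty(\ree).
\end{equation}

Now fix $\eps$ small. By \eqref{HF} and Claim \ref{wires}(3), we have $W\cdot\nabla U\ge0$ and $|F|\le|\nabla U|/2$ everywhere, and
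\[
|\nabla U|\gtrsim U_3/\delta\qquad\text{on }\supp W\cup\supp F .
\]
From here on constants may depend on all the parameters. We have shown that $V\cdot\nabla U\ge|\nabla U|^2/2$ and $|V|\lesssim|\nabla U|$. Put $A=\Id$ where $\nabla U=0$. Elsewhere use the rank two formula familiar from quasi-Newton methods,
\[
A:=\Id-\frac{\nabla U\otimes\nabla U}{|\nabla U|^2}+\frac{V\otimes V}{V\cdot\nabla U}.
\]
This matrix is symmetric and bounded, and $A\nabla U=V$. If $\xi^\perp$ is the component of $\xi$ orthogonal to $\nabla U$, then
\[
A\xi\cdot\xi=|\xi^\perp|^2+\frac{(V\cdot\xi)^2}{V\cdot\nabla U}\gtrsim|\xi|^2 .
\]
So $A$ is elliptic. It equals $\Id$ outside $\supp W\cup\supp F$, which contains no critical point of $U$. Hence $A\in C^1(\Omega)$. Since $\|U\|_{2,X}\lesssim U_3(X)$, the formula gives
\[
|A-\Id|+\delta|\nabla A|\lesssim\frac{\delta\,\|W+F\|_{1,X}}{U_3}\lesssim\beta^*(X).
\]
Here we used \eqref{HF} for $F$, and \eqref{zone} and Claim \ref{wires}(2) for $W$. This is the bound on $\kappa_A$.

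By \eqref{flux}, $\dv A\nabla U=0$ in $\Omega$. Outside the sets $K_e$ we have $U\ge U_3/2>0$, and so $U>0$ everywhere by the maximum principle. Since $U\lesssim U_1$, it vanishes continuously on $\pO$. Thus $U$ is the Green function with pole at infinity, and \eqref{flux} says that $\mu$ is the elliptic measure.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{s5}

For bounded domains, the proofs below use Theorem \ref{bounded} in place of Theorem \ref{quant}.

\begin{proof}[Proof of Theorem \ref{main2}]
The elliptic measure of a Carleson perturbation of the Laplacian belongs to $A_\infty(\omega_0)$ by \cite{AHMT,FP}. It satisfies \eqref{decay} by Lemma \ref{cfms}.

Conversely, suppose that $h\in A_\infty(\omega_0)$ and that \eqref{decay} holds. Then $\mu$ is doubling, and hence admissible. Take $\Lambda$ as in Lemma \ref{weights}, and let $A$ be given by Theorem \ref{quant}. Since $\kappa_A\lesssim\beta^*$, Lemma \ref{weights} with $\nu=\omega_0$ gives (1) and (2).

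For (3), let $t=\|\log h\|_{BMO(\omega_0)}$ be small. By the John--Nirenberg inequality, $h$ satisfies a reverse H\"older inequality with uniform constants. Moreover $\mu(B)/\omega_0(B)$ is comparable to the exponential of the average of $\log h$ on $B$. So the values of this ratio on concentric balls of radii $r\le R$ differ by a factor of at most $C(R/r)^{Ct}$. As $\omega_0$ is admissible, $\mu$ is admissible with uniform constants once $t\le t_0$. Lemma \ref{weights} now gives (3).

In a chord-arc domain $\omega_0\in A_\infty(\sigma)$ by \cite{DJ,Sem}, so we may also take $\nu=\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Lemma \ref{cfms} shows that (1) implies (2). Under (2) we have $\mu\in A_\infty(\omega_0)$, because $\omega_0\in A_\infty(\sigma)$. So Theorem \ref{main2} gives (3), and (3) trivially implies (4). Finally, the elliptic measure of a DKP operator in a chord-arc domain is in $A_\infty(\sigma)$. This follows from \cite{KP} and \cite{DJ}; see \cite{HMMTZ}. Hence (4) implies (1).
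\end{proof}

\begin{proof}[Proof of Corollary \ref{main3}]
In both settings $\omega_0$ is a multiple of surface measure.

In the half-space, the vanishing weak DKP condition implies $k\in A_\infty$ and $\log k\in VMO$ by \cite{BTZ}, and \eqref{decay} holds by Lemma \ref{cfms}. The converse is Theorem \ref{main2}(2), since $\kappa_A$ controls the distance from $A$ to a constant matrix on Whitney regions.

In the ball, the necessity of $\log k\in VMO$ is Escauriaza's theorem \cite{Esc}. Conversely, let $\log k\in VMO$. The argument for Theorem \ref{main2}(3) gives the reverse H\"older inequality and \eqref{decay} at small scales. They then hold at all scales, because the sphere is compact. So Theorem \ref{main2}(2) applies.
\end{proof}

\section{Remarks concerning the work of Fefferman, Kenig and Pipher}\label{s6}

In the half-plane, every doubling measure satisfies \eqref{decay}, and the construction in \cite{FKP} applies to every $A_\infty$ weight. For $n\ge2$, condition \eqref{decay} is a real restriction. The weight $k(x)=(1+|x|)^{-1}$ on $\mathbb R^n$ belongs to $A_\infty$ and has $\log k\in VMO$. But it gives $B(0,R)$ mass comparable to $R^{n-1}$ for large $R$, so it is not the kernel of any elliptic operator.

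Our construction uses $n\ge2$ to keep the arcs disjoint, to keep the end segments away from them, and to have $\lambda_r\to\infty$. We make no claim for general planar domains. We also prescribe the elliptic measure for one pole only.

Theorem \ref{quant} applies to singular measures as well. For instance, if $\mu$ is admissible and $\beta(B)\to0$ uniformly as $r(B)\to0$, then $\mu$ is the elliptic measure of a matrix that is continuous on $\overline\Omega$ and equals the identity on $\pO$.

\appendix
\section{An extension of Theorem \ref{quant} to bounded domains}

Let $\Omega$ be a bounded uniform domain with the capacity density condition, and fix $X_0\in\Omega$. Constants may now depend on $\delta(X_0)/\diam\Omega$. Let $U_0$ and $\omega_0$ be the harmonic Green function and measure with pole $X_0$. A ball of radius larger than $2\diam\Omega$ is replaced by the concentric ball of that radius. Lemma \ref{cfms} holds away from the pole, and Lemma \ref{weights} holds with the same proof.

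\begin{theorem}\label{bounded}
Theorem \ref{quant} holds for admissible probability measures $\mu$ on $\pO$ and the elliptic measure with pole $X_0$.
\end{theorem}

\begin{proof}
We may assume that $\Lambda\ge2$. Carry out Sections \ref{s3} and \ref{s4} in the uniform domain $\Omega'=\Omega\setminus\{X_0\}$, where the puncture plays the role of infinity. Whitney cubes, $\qd$, $\td$ and the norms $\|\cdot\|_{m,X}$ now refer to $\delta'(X)=\min(\delta(X),|X-X_0|)$, which replaces $\delta$ in all estimates. The balls $B_X$ are defined as before, so $\mu(B_X)\approx1$ near $X_0$. The points $X_B$ are chosen with $\delta'(X_B)\approx r(B)$. Test functions are taken to vanish near $X_0$. There are two changes.

First, put $c_I=1$ for the cubes within distance $\delta(X_0)/2$ of $X_0$. Since $\mu$ and $\omega_0$ have the same mass, \eqref{U1} remains true. Near $X_0$ we have $U_1=U_0\approx|X-X_0|^{1-n}$. So \eqref{updown} holds, and $\Delta U_1=0$ there, which replaces the last estimate of \eqref{U1} in that region. Lemmas \ref{U2} and \ref{absorb} are unchanged.

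Second, normalize $\delta(X_0)=1$, and keep the hubs of generation $l\ge1$. For each $l\le0$ use a single hub, at distance $\approx\rho^{1-l}$ from $X_0$, with $s_i=\rho^{1-l}$ and with $\mu(B_i)$ replaced by $1$. Its function $\Xi_i=\chi_l$ vanishes on $B(X_0,s_i)$ and equals $1$ outside $B(X_0,2s_i)$. Join it by solid edges to all hubs of generation $l+1$.

For small $\rho$ we still have $\chi_l=1$ on $\supp\chi_{l+1}$, and $U_2$ still drops by a factor $4$ along edges. So \eqref{LP} and \eqref{Rsum} hold. For the edge between generations $l$ and $l+1\le0$, we have $\mu_{ij}=1$ and $\mu_{ij}+\iint\nabla U_1\cdot\nabla(\Xi_i\Xi_j)=0$. The gradient $\nabla(\Xi_i\Xi_j)$ is supported within bounded distance of the hub. So the estimates for $b_{ij}$ follow directly from the local bounds on $U_3-a_iU_1$. For the edges from generation $0$ we have $\Xi_i\Xi_j=\Xi_j$, and the earlier estimates apply.

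The rest of the proof is the same. We obtain $A$, and a positive solution $U$ in $\Omega'$ that vanishes on $\pO$ and satisfies \eqref{flux} for test functions vanishing near $X_0$. Near the pole,
\[
|A-\Id|+\delta'|\nabla A|\lesssim\beta^*\lesssim|X-X_0|^2,
\]
so $A$ extends to a $C^1$ matrix on $\Omega$. The set $\{D\le R'+C\}$ stays away from $X_0$. Hence $U\approx|X-X_0|^{1-n}$ and $|\nabla U|\lesssim|X-X_0|^{-n}$ near the pole. Applying \eqref{flux} to $\varphi-\varphi(X_0)$, cut off near $X_0$, and passing to the limit gives
\[
-\iint_\Omega A\nabla U\cdot\nabla\varphi=\int\varphi\,d\mu-\varphi(X_0)\qquad\text{for all }\varphi\in C_c^\infty(\ree).
\]
Thus $U$ is the Green function with pole $X_0$, and the Riesz formula identifies $\mu$ with $\omega_L^{X_0}$. Finally, the quasihyperbolic distance of $\Omega'$ dominates that of $\Omega$. So the bound on $\kappa_A$ holds with the original $\beta^*$.
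\end{proof}

\end{document}
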